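\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,breaklinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{quest}[thm]{Question}
\newtheorem{example}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\HdR}{H^1_{\mathrm{dR}}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title{Residues on $p$-adic annuli and W\"ustholz's theorem}
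\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of W\"ustholz's theorem on periods for the toric periods of a commutative algebraic group at a finite place. As a consequence, the residue on a $p$-adic annulus of a differential of the second kind over $\Qb$ is either zero or transcendental. We determine all the $\Qb$-linear relations between the toric periods of an abelian variety, as well as the algebraic de Rham classes in the kernel of the $p$-adic monodromy operator. There is no assumption on the dimension, the toric rank or the height. Our examples concern Eisenstein series at several Tate parameters, Lauricella functions and newforms of weight two.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}
Let $X$ be a smooth projective connected curve over $\Qb$, and fix a prime $p$ and an embedding $\Qb\subset\C_p$. By an \emph{annulus} of $X$ we mean an open subspace $e$ of the rigid analytic curve $X^{\an}$ over $\C_p$, together with a coordinate $z$ identifying it with $\{r_1<|z|<r_2\}$, where $r_1,r_2\in|\C_p^\times|$. If $\omega$ is a rational differential on $X$, defined over $\Qb$ and without poles in $e$, we write
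\begin{equation*}
\omega|_e=\sum_{k\in\Z}a_kz^k\,\frac{dz}{z}\quad\text{and}\quad \Res_e\omega=a_0\in\C_p .
\end{equation*}
The number $\Res_e\omega$ plays the role of the complex period $\frac{1}{2\pi i}\oint\omega$.

When $X$ is a Tate curve with parameter $q$, the residues of the two standard differentials of the first and second kind are algebraic multiples of $E_4(q)^{1/4}$ and $E_2(q)/E_4(q)^{1/4}$, where $E_k$ is the normalised Eisenstein series of weight $k$. Bertrand showed that the first of these numbers is transcendental \cite{Bertrand76}, and later that the two are algebraically independent \cite{Bertrand78}. The parameter $q$ itself was treated by Barr\'e-Sirieix--Diaz--Gramain--Philibert \cite{BDGP} and Nesterenko \cite{Nesterenko}.

Residues in a degenerating family of curves are values of $G$-functions, a point of view developed by Andr\'e \cite{AndreBook,Andre96}. In any genus, Bombieri's method \cite{Bombieri} then gives linear independence over a fixed number field. It requires, however, that the fibre be very close to the degenerate one in terms of its height. This leaves the following two questions, to which we know of no general answer in the literature.

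\begin{quest}
\label{quest:1}
Can $\Res_e\omega$ be a non-zero algebraic number, if $\omega$ is of the second kind?
\end{quest}

\begin{quest}
\label{quest:2}
What are the $\Qb$-linear relations between the numbers $\Res_e\omega$, as $X$, $e$ and $\omega$ vary?
\end{quest}

For complex periods, both are answered by the analytic subgroup theorem of W\"ustholz \cite{Wustholz}; see also Huber--W\"ustholz \cite{HW}. That theorem has a $p$-adic version, due to Matev \cite{Matev} and Fuchs--Pham \cite{FP}, which applies to logarithms of algebraic points. Over $\C$ a period is a logarithm of the origin. The $p$-adic logarithm of the origin is zero, so the $p$-adic version carries no information about residues.

In this paper we answer both questions. Let $J$ be the Jacobian of $X$. In \S\ref{sec:residues} we attach to $e$ an abelian subvariety $A_e\subset J$. It is non-zero if $e$ is \emph{non-separating}, that is, if the complement in $X^{\an}$ of a circle $\{|z|=r\}\subset e$ is connected.

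\begin{thm}
\label{thm:curves}
Let $\omega$ be a differential of the second kind on $X$, defined over $\Qb$ and without poles in the annulus $e$.
\begin{enumerate}
\item If the class of $\omega$ in $\HdR(X)=\HdR(J)$ restricts to zero on $A_e$, then $\Res_e\omega=0$.
\item Otherwise, $\Res_e\omega$ is transcendental.
\end{enumerate}
In particular, if $J$ is simple and $e$ is non-separating, then $\Res_e\omega$ is transcendental unless $\omega$ is exact.
\end{thm}

For Question \ref{quest:2} we need some more notation. Let $G$ be a connected commutative algebraic group over $\Qb$. A \emph{cocharacter} of $G$ will mean a homomorphism $\chi\colon\Gm^{\an}\to G^{\an}$ of rigid analytic groups over $\C_p$. Writing $t$ for the coordinate on $\Gm$, we define $\varpi(\chi)\in\Lie G\otimes\C_p$ as the image of $t\,\frac{d}{dt}$ under the derivative of $\chi$. For an invariant differential $\omega$ on $G$ we have
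\begin{equation*}
\chi^*\omega=\langle\omega,\chi\rangle\,\frac{dt}{t},\qquad\text{where }\langle\omega,\chi\rangle=\omega(\varpi(\chi)),
\end{equation*}
and we call $\langle\omega,\chi\rangle$ a \emph{toric period}. Every $\Res_e\omega$ is a toric period of a generalised Jacobian (Proposition \ref{prop:residue}). Our main result is the following.

\begin{thm}
\label{thm:main}
Let $\chi$ be a cocharacter of $G$ and let $W\subset\Lie G$ be a $\Qb$-subspace with $\varpi(\chi)\in W\otimes\C_p$. Then $\chi$ factors through a connected algebraic subgroup $H\subset G$, defined over $\Qb$, such that $\Lie H\subset W$.
\end{thm}

It follows that every linear relation between toric periods is a consequence of bilinearity and functoriality (Remark \ref{rmk:relations}). For an abelian variety $A$ over $\Qb$, this can be made explicit. Let $Y(A)$ be the cocharacter lattice of the torus in the $p$-adic uniformisation of $A$; its rank is the toric rank of the semistable reduction. Toric periods on the universal vector extension give a pairing between $\HdR(A)$ and $Y(A)$. Here and below, de Rham cohomology is taken over $\Qb$.

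\begin{thm}
\label{thm:abelian}
The map
\begin{equation*}
\HdR(A)\otimes_{\End(A)}Y(A)\to\C_p,\qquad \eta\otimes\chi\mapsto\langle\eta,\chi\rangle
\end{equation*}
is injective, and the non-zero elements of its image are transcendental. In particular, if the distinct simple isogeny factors $A_i$ of $A$ have dimensions $g_i$ and toric ranks $t_i$, then the image has dimension
\begin{equation*}
\sum_i\frac{2g_it_i}{\operatorname{rank}\End(A_i)}
\end{equation*}
over $\Qb$.
\end{thm}

Recall next that $\HdR(A)\otimes\C_p$ carries a monodromy operator $N$, which vanishes if and only if $A$ has potentially good reduction at the chosen place \cite{CI}. For a simple abelian variety, we find that it is enough to test $N$ on a single non-zero algebraic class.

\begin{thm}
\label{thm:monodromy}
A class $\eta\in\HdR(A)$ satisfies $N\eta=0$ if and only if it is pulled back from a quotient of $A$ with potentially good reduction at the chosen place.
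\end{thm}

Section \ref{sec:periods} contains the construction of the cocharacters that we need, and Section \ref{sec:main} the proof of Theorem \ref{thm:main}. The plan of that proof is the one used over $\C$ by Baker and W\"ustholz (see \cite{BW}): we construct a form which vanishes to high order at the origin, extrapolate to torsion points and apply a zero estimate, in our case Philippon's \cite{Philippon}. For the extrapolation we use a Schwarz lemma on wide annuli, as Bertrand did for a Tate curve \cite{Bertrand76}.

The difference from both of these settings is that the $p$-adic exponential of $W$ is only defined on a small ball. The one global object at our disposal is the curve $\chi$, whose direction is in general transcendental. We therefore encode the derivatives along $W$ in polynomials of small degree, and restrict these to $\chi$. The growth of $\chi$ is controlled by the duplication formula alone, so the argument needs neither theta functions on $G$ nor total degeneration.

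In Section \ref{sec:relations} we deduce Theorems \ref{thm:curves}, \ref{thm:abelian} and \ref{thm:monodromy}, and in Section \ref{sec:examples} we work out some examples. We stress that our results are linear and concern toric periods only. They say nothing about the multiplicative periods of $A$, or about $\mathcal{L}$-invariants.

\section{Toric periods}
\label{sec:periods}
\subsection{Cocharacters}
\label{sec:cocharacters}
All algebraic groups are commutative and, unless stated otherwise, defined over $\Qb$. The pairing $\langle\omega,\chi\rangle$ is linear in $\omega$ and additive in $\chi$. For a homomorphism $\varphi$ of algebraic groups, it satisfies
\begin{equation}
\label{eq:functoriality}
\langle\varphi^*\omega,\chi\rangle=\langle\omega,\varphi\circ\chi\rangle .
\end{equation}
If $\exp_G$ denotes the $p$-adic exponential of $G$, then for $t$ close to $1$ we have
\begin{equation}
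\label{eq:local}
\chi(t)=\exp_G(\varpi(\chi)\log t).
\end{equation}
There is a smallest algebraic subgroup of $G$ through which $\chi$ factors. It is connected, since $\Gm^{\an}$ is, and we say that it is \emph{generated} by $\chi$.

\begin{lemma}
\label{lemma:torsion}
Let $\chi$ be a non-trivial cocharacter of $G$. Then $\varpi(\chi)\neq0$. For all but finitely many primes $\ell$, the group $\chi(\mu_\ell)$ has order $\ell$ and is contained in $G(\Qb)$.
\end{lemma}
\begin{proof}
The kernel of $\chi$ is a proper analytic subset of $\Gm^{\an}$, so it has finitely many points on the circle $|t|=1$. This gives the first assertion, by \eqref{eq:local}, and shows that $\chi$ is injective on $\mu_\ell$ for almost all $\ell$. Finally, $G[\ell]$ is a finite scheme over $\Qb$, so its $\C_p$-points are algebraic.
\end{proof}

\begin{lemma}
\label{lemma:lift}
Let $G$ be an extension of an abelian variety $A$ by a vector group $V$. Every cocharacter $\chi$ of $A$ lifts uniquely to a cocharacter of $G$.
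\end{lemma}
\begin{proof}
The space $\Gm^{\an}$ is quasi-Stein, so $H^1(\Gm^{\an},\OO)=0$ by \cite{Kiehl}. Hence $\chi$ lifts to an analytic map $s\colon\Gm^{\an}\to G^{\an}$. The function $c(t,u)=s(tu)-s(t)-s(u)$ takes values in $V$ and satisfies
\begin{equation*}
c(t,u)+c(tu,w)=c(u,w)+c(t,uw).
\end{equation*}
Let $b(t)$ be the constant term of $c(t,w)$ as a Laurent series in $w$. Taking constant terms in $w$ gives $c(t,u)+b(tu)=b(u)+b(t)$, so $s+b$ is a homomorphism.

Two lifts differ by a function $b'$ with $b'(tu)=b'(t)+b'(u)$. Taking constant terms in $u$ gives $b'=0$.
\end{proof}

\subsection{Abelian varieties}
\label{sec:abelian}
Let $A^\natural$ be the universal vector extension of an abelian variety $A$. Its invariant differentials are identified with $\HdR(A)$ \cite{MM}. For $\eta\in\HdR(A)$ and a cocharacter $\chi$ of $A$, we set $\langle\eta,\chi\rangle=\langle\eta,\chi^\natural\rangle$, where $\chi^\natural$ is the lift of $\chi$ to $A^\natural$. By the uniqueness in Lemma \ref{lemma:lift}, this pairing is additive in $\chi$ and satisfies \eqref{eq:functoriality}.

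Any other vector extension $G$ of $A$ receives a canonical map from $A^\natural$. Therefore, if $\omega$ is an invariant differential on $G$ with class $[\omega]\in\HdR(G)=\HdR(A)$, and $\chi_G$ is the lift of $\chi$ to $G$, then
\begin{equation}
\label{eq:anyextension}
\langle\omega,\chi_G\rangle=\langle[\omega],\chi\rangle .
\end{equation}

By the uniformisation theorem \cite{BL}, we have $A^{\an}=\widetilde{A}/\Lambda$. Here $\widetilde{A}$ is an extension of an abelian variety with good reduction by a torus $\mathbb{T}$, and $\Lambda$ is a discrete lattice of rank $\dim\mathbb{T}$. These data are functorial in $A$. As $\Lambda$ is discrete, the group $Y(A)=\Hom(\Gm,\mathbb{T})$ embeds in the group of cocharacters of $A$. It is zero exactly when $A$ has potentially good reduction.

According to Coleman--Iovita \cite{CI}, the monodromy operator is, up to normalisation, the composition
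\begin{equation*}
\HdR(A)\otimes\C_p\to\HdR(\mathbb{T}/\C_p)\to\Hom(\Lambda,\C_p)\to\HdR(A)\otimes\C_p .
\end{equation*}
The first map is the pull-back, the second is the isomorphism given by the valuations of the characters of $\mathbb{T}$ on $\Lambda$, and the third is injective. Thus
\begin{equation}
\label{eq:kerN}
N\eta=0\iff\langle\eta,\chi\rangle=0\ \text{ for all }\chi\in Y(A).
\end{equation}

\subsection{Residues on annuli}
\label{sec:residues}
Let $e$ be an annulus of $X$. Choose $r\in|\C_p^\times|$ with $r_1<r<r_2$, and let $U$ be the complement in $X^{\an}$ of the circle $\{|z|=r\}$. Then $\{e,U\}$ is an admissible covering, and
\begin{equation*}
e\cap U=e_-\sqcup e_+,\qquad e_-=\{r_1<|z|<r\},\quad e_+=\{r<|z|<r_2\}.
\end{equation*}
Shrinking $e$ around the circle affects nothing in what follows, so we may assume that infinitely many points of $X(\Qb)$ lie outside $e$.

Let $\fm$ be a non-zero effective divisor on $X$ supported outside $e$. The generalised Jacobian $J_\fm$ classifies line bundles of degree zero with a trivialisation along $\fm$. Its Lie algebra is $H^1(X,\OO(-\fm))$. The Abel--Jacobi map identifies its invariant differentials with $H^0(X,\Omega^1(\fm))$, and the resulting pairing is that of Serre duality, up to sign \cite{Serre}.

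Glue the trivial line bundles on $e\times\Gm^{\an}$ and $U\times\Gm^{\an}$ by the function equal to $1$ on $e_-$ and to $t$ on $e_+$. The result is trivialised on $U$, hence along $\fm$. Over each closed annulus of $\Gm^{\an}$ it is algebraic, by relative GAGA \cite{Kopf}. It is trivial at $t=1$, so it has degree zero, and it is multiplicative in $t$. We obtain in this way a cocharacter $\chi_{e,\fm}$ of $J_\fm$. Let $\chi_e$ be its image in $J$, which does not depend on $\fm$, and let $A_e\subset J$ be the abelian subvariety generated by $\chi_e$.

This gluing construction is classical in the uniformisation of Jacobians. We include the proof of the properties that we use.

\begin{prop}
\label{prop:residue}
With a sign which does not depend on $\omega$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item\label{res:general} For all $\omega\in H^0(X,\Omega^1(\fm))$, we have $\Res_e\omega=\pm\langle\omega,\chi_{e,\fm}\rangle$.
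\item\label{res:second} If moreover $\omega$ is of the second kind, then $\Res_e\omega=\pm\langle[\omega],\chi_e\rangle$.
\item\label{res:nonsep} If $U$ is connected, then $A_e\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
The vector $\varpi(\chi_{e,\fm})$ is the class of the \v{C}ech cocycle $c$ equal to $0$ on $e_-$ and to $1$ on $e_+$. Choose an effective divisor $\Delta$, disjoint from $e$ and $\fm$, with $H^1(X,\OO(\Delta-\fm))=0$. Then $c=h_1-h_0$, where $h_0$ is analytic on $e$ and $h_1$ is a section of $\OO(\Delta-\fm)$ on $U$. Up to sign, the class of $c$ is therefore the coboundary of the principal part of $h_1$ along $\Delta$, and
\begin{equation*}
\langle\omega,\chi_{e,\fm}\rangle=\pm\sum_{P\in\Delta}\Res_P(h_1\omega).
\end{equation*}
The space $U$ is a wide open space, or a disjoint union of two such, with ends $e_-$ and $e_+$. The differential $h_1\omega$ is regular on $U$ away from $\Delta$. By the residue theorem \cite[Proposition 4.3]{Coleman}, the sum above is equal, up to sign, to
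\begin{equation*}
\Res_{e_+}(h_1\omega)-\Res_{e_-}(h_1\omega)=\Res_e((h_0+1)\omega)-\Res_e(h_0\omega)=\Res_e\omega .
\end{equation*}
This proves \ref{res:general}.

The restriction of $\omega$ to the maximal torus of $J_\fm$ is given by the residues of $\omega$ at the points of $\fm$. If these vanish, then $\omega$ descends to the quotient of $J_\fm$ by that torus. The quotient is a vector extension of $J$, so \ref{res:second} follows from \eqref{eq:anyextension}.

For \ref{res:nonsep}, suppose that $\chi_e(-1)=0$. Then there are units $f_0$ on $e$ and $f_1$ on $U$ with $f_1=f_0$ on $e_-$ and $f_1=-f_0$ on $e_+$. Their squares glue to an analytic function on $X^{\an}$, which is constant. Since $e$ and $U$ are connected, $f_0$ and $f_1$ are constant too, a contradiction.
\end{proof}

\section{The subgroup theorem}
\label{sec:main}
In this section, $G$ is a connected group of dimension $n\geq1$. We embed it as a locally closed subvariety of a projective space with coordinates $Z=(Z_0,\dots,Z_\nu)$, in such a way that the origin is $(1:0:\dots:0)$.

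\subsection{The growth of a cocharacter}
\label{sec:growth}
For $f=\sum a_kt^k\in\OO(\Gm^{\an})$ and $r>0$, let $|f|_r=\max_k|a_k|r^k$. This is a multiplicative norm, and $|f(t)|\leq|f|_{|t|}$. For a vector of functions, we take the maximum over the entries. If $f\neq0$ and $r\geq1$, put
\begin{equation*}
m(f,r)=\log|f|_r+\log|f|_{1/r}.
\end{equation*}

\begin{lemma}
\label{lemma:schwarz}
If a non-zero $f\in\OO(\Gm^{\an})$ vanishes to order at least $S\geq0$ at $t=1$, then
\begin{equation*}
2\log|f|_1\leq m(f,r)-S\log r\quad\text{for all }r\geq1 .
\end{equation*}
\end{lemma}
\begin{proof}
For every $k$ we have $|a_k|^2\leq|f|_r|f|_{1/r}$, which is the case $S=0$. In general, apply this to $f/(t-1)^S$, and note that $|t-1|_r=r$ and $|t-1|_{1/r}=|t-1|_1=1$.
\end{proof}

\begin{prop}
\label{prop:growth}
Let $\chi$ be a cocharacter of $G$. There is a vector $\theta=(\theta_0,\dots,\theta_\nu)$ of analytic functions on $\Gm^{\an}$, without common zeros, such that $\chi=(\theta_0:\dots:\theta_\nu)$. Furthermore, there are $c,\rho>0$ with
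\begin{equation*}
m(\theta,r)\leq c(\log r)^\rho\quad\text{whenever }\log r\geq1 .
\end{equation*}
\end{prop}
\begin{proof}
The section $\chi^*Z_0$ is non-zero at $t=1$, so it has finitely many zeros in each closed annulus. The product
\begin{equation*}
\theta_0(t)=\prod_{|a|\geq1}(1-t/a)\prod_{|a|<1}(1-a/t),
\end{equation*}
taken over these zeros with multiplicity, therefore converges on $\Gm^{\an}$. The functions $\theta_i=\theta_0\cdot(Z_i/Z_0)\circ\chi$ are analytic and have no common zeros.

Choose forms $\Phi_0,\dots,\Phi_\nu$ of a common degree $d\geq2$, not all zero at the origin, which represent multiplication by $2$ near the origin. Since $2\chi(t)=\chi(t^2)$, the vectors $\Phi(\theta(t))$ and $\theta(t^2)$ are proportional for $t$ close to $1$, and hence for all $t$. As the second vector is nowhere zero, we have
\begin{equation*}
\Phi(\theta(t))=h(t)\,\theta(t^2)
\end{equation*}
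for some $h\in\OO(\Gm^{\an})$ with $h(1)\neq0$. Thus $|h|_r\,|\theta|_{r^2}\leq C|\theta|_r^d$ for all $r>0$, where $C$ is a constant. By Lemma \ref{lemma:schwarz}, $m(h,r)$ is bounded below. Hence there is $c'\geq0$ with $m(\theta,r^2)\leq d\,m(\theta,r)+c'$, and so
\begin{equation*}
m(\theta,r^2)+c'\leq d\,\bigl(m(\theta,r)+c'\bigr)\quad\text{for all }r\geq1 .
\end{equation*}
The function $m(\theta,r)$ is bounded for $1\leq\log r\leq2$. Iterating the last inequality gives the result with $\rho=\log d/\log2$.
\end{proof}

\subsection{Derivatives along a hyperplane}
\label{sec:derivatives}
Assume that $n\geq2$. Let $W\subset\Lie G$ be a hyperplane with basis $\partial_1,\dots,\partial_{n-1}$, and let $\Sigma\subset G(\Qb)$ be a finite subgroup. For $u=(u_1,\dots,u_{n-1})$ close to $0$, write
\begin{equation*}
\varepsilon(u)=\exp_G(u_1\partial_1+\dots+u_{n-1}\partial_{n-1}),
\end{equation*}
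and let $\xi(u)=(1,\xi_1(u),\dots,\xi_\nu(u))$ be the coordinates of this point. The $\xi_i$ are power series with coefficients in $\Qb$. A form $F$ \emph{vanishes to order at least $S$ along $W$} at $\sigma\in G(\Qb)$ if its value at $\sigma+\varepsilon(u)$, in an affine chart, lies in the ideal $(u)^S$. This is a condition on formal power series over $\Qb$, so it has the same meaning over $\C$ and over $\C_p$.

There is a vector $R(Z,Z')$ of bihomogeneous forms, of some bidegree $(\delta,\delta)$, which is non-zero on $\Sigma\times\{0\}$ and represents the addition of $G$ near this set. Indeed, let $L$ be a linear form without zeros on $\Sigma$. The pull-backs of the $Z_i/L$ under addition are regular near the finite set $\Sigma\times\{0\}$, so they have a common denominator without zeros on it. We take for $R$ the vector of numerators.

The following device is usually attributed to Anderson, Baker and Coates. For a form $F$ of degree $D$ and $\tau\in\Z_{\geq0}^{n-1}$, define
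\begin{equation*}
F_\tau(Z)=\Bigl(\frac{\partial}{\partial u}\Bigr)^{\tau}F\bigl(R(Z,\xi(u))\bigr)\Big|_{u=0}.
\end{equation*}
This is a form whose degree $\delta D$ does not depend on $\tau$. Let $\tilde\sigma$ be a vector of coordinates for $\sigma\in\Sigma$. Then $R(\tilde\sigma,\xi(u))$ is a vector of coordinates for $\sigma+\varepsilon(u)$, so $F$ vanishes to order at least $S$ along $W$ at $\sigma$ if and only if
\begin{equation}
\label{eq:order}
F_\tau(\tilde\sigma)=0\quad\text{for all }|\tau|<S .
\end{equation}

Choose an affine neighbourhood of the origin in $G\cap\{Z_0\neq0\}$. Let $x_1,\dots,x_s$ be generators of its coordinate ring which vanish at the origin and include the $Z_i/Z_0$ for $i\geq1$. Viewing $\partial_j$ as an invariant vector field, we have $\partial_jx_i=Q_{ij}(x)$ for some polynomials $Q_{ij}$. We rescale the $\partial_j$, $R$ and the $\tilde\sigma$, so that the coefficients of $Q_{ij}$ and $R$ and the entries of the $\tilde\sigma$ lie in the ring of integers $\OO_K$ of a number field $K$.

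By the \emph{size} of an algebraic integer we mean the largest modulus of its complex conjugates.

\begin{lemma}
\label{lemma:size}
There is a constant $c$ with the following property. Let $F$ be a form of degree $D$ whose coefficients lie in $\OO_K$ and have size at most $B$. If $S\geq\max\{D,2\}$ and $|\tau|\leq2S$, then the coefficients of $F_\tau$ lie in $\OO_K$ and have size at most $BS^{cS}$.
\end{lemma}
\begin{proof}
Call the sum of the sizes of the coefficients of a polynomial its length. The length of $F(R(Z,Z'))$ is at most $Be^{O(D)}$. It is therefore enough to show that $(\partial^\tau P)(0)$ is an element of $\OO_K$ of size $S^{O(S)}$, for every monomial $P$ in $x_1,\dots,x_s$ of degree at most $\delta D$.

This number is the constant term of the polynomial obtained from $P$ by $|\tau|$ applications of the operators $\sum_iQ_{ij}\,\partial/\partial x_i$. Each application preserves integrality and raises the degree by $O(1)$. The degree thus remains $O(S)$, and each application multiplies the length by $O(S)$.
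\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\label{sec:proofmain}
We use the following special case of Philippon's zero estimate.

\begin{thm}[{\cite[Th\'eor\`eme 2.1]{Philippon}}]
\label{thm:philippon}
Let $G$ be a connected commutative algebraic group of dimension $n$ over $\C$, embedded in a projective space. There is a constant $c_0$, depending only on the embedded group, with the following property. Let $\Sigma\subset G(\C)$ be a finite subgroup, $W\subset\Lie G$ a subspace, and $D,T\geq1$ integers. Suppose that a form of degree $D$, not identically zero on $G$, vanishes to order at least $nT+1$ along $W$ at every point of $\Sigma$. Then there is a connected algebraic subgroup $G'\neq G$ such that
\begin{equation*}
T^{\dim W-\dim(W\cap\Lie G')}\cdot\#\bigl((\Sigma+G')/G'\bigr)\leq c_0D^{\,n-\dim G'}.
\end{equation*}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
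Let $H$ be the subgroup generated by $\chi$. Replacing $G$ by $H$ and $W$ by $W\cap\Lie H$, we may assume that $\chi$ generates $G$, and we must show that $W=\Lie G$. Suppose that this fails. After enlarging $W$, we may assume that it is a hyperplane.

Fix an embedding $\Qb\subset\C$. Among the connected algebraic subgroups of $G_\C$ whose Lie algebra is contained in $W_\C$ there is a largest one, $H_0$. It is stable under $\operatorname{Aut}(\C/\Qb)$, hence defined over $\Qb$. We pass to the quotient by $H_0$. The cocharacter $\chi$ remains non-trivial, and now
\begin{equation}
\label{eq:nosubgroup}
\Lie G'\not\subset W_\C\quad\text{for every non-zero connected subgroup }G'\subset G_\C .
\end{equation}
By Lemma \ref{lemma:torsion} we have $W\neq0$, so $n=\dim G\geq2$.

Fix a projective embedding as above, let $c_0$ be the constant of Theorem \ref{thm:philippon} and put $c_1=2^{n+1}n!\,(2n+2)^{n-1}$. By Lemma \ref{lemma:torsion}, there is a prime
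\begin{equation*}
\ell>c_0c_1
\end{equation*}
for which $\Sigma=\chi(\mu_\ell)$ is a subgroup of $G(\Qb)$ of order $\ell$. We make the choices of \S\ref{sec:derivatives} for this $\Sigma$, and take $\theta$ as in Proposition \ref{prop:growth}. From now on, implied constants may depend on all these data.

Let $T$ be a large integer and $S=nT+1$. Let $D$ be the least positive integer with $D^n\geq2\,n!\,(2S)^{n-1}$. Then
\begin{equation}
\label{eq:DT}
D^n\leq c_1T^{n-1};
\end{equation}
in particular, $D=O(S^{1-1/n})$ and $D\leq S$.

\medskip
\emph{The auxiliary form.} Some $n+1$ of the coordinates $Z_i$ are algebraically independent on the cone over $G$. We look for a non-zero form $F$ of degree $D$ in these coordinates which vanishes to order at least $2S$ along $W$ at the origin. There are at least $D^n/n!\geq2(2S)^{n-1}$ unknown coefficients. By \eqref{eq:order} and Lemma \ref{lemma:size}, they must satisfy at most $(2S)^{n-1}$ linear equations, with coefficients in $\OO_K$ of size $S^{O(S)}$. Siegel's lemma over $K$ \cite[\S2.9]{BG} gives a solution $F$ with coefficients in $\OO_K$ of size $S^{O(S)}$. By the choice of the coordinates, $F$ is not identically zero on $G$.

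By Lemma \ref{lemma:size} again, for $|\tau|<S$ and $\sigma\in\Sigma$, the number $\alpha=F_\tau(\tilde\sigma)$ lies in $\OO_K$ and has size $S^{O(S)}$. If it is non-zero, it divides its norm, a non-zero rational integer of size $S^{O(S)}$. Its $p$-adic absolute value then satisfies
\begin{equation}
\label{eq:liouville}
\log|F_\tau(\tilde\sigma)|\geq-O(S\log S).
\end{equation}

\medskip
\emph{Extrapolation along $\chi$.} For $|\tau|<S$, let $f_\tau=F_\tau\circ\theta\in\OO(\Gm^{\an})$. We claim that $f_\tau$ vanishes to order at least $S$ at $t=1$.

By hypothesis, $\varpi(\chi)=\sum w_j\partial_j$ for some $w\in\C_p^{n-1}$. For $(t,u)$ close to $(1,0)$, the vector $R(\theta(t),\xi(u))$ is non-zero and, by \eqref{eq:local}, it represents the point
\begin{equation*}
\chi(t)+\varepsilon(u)=\varepsilon(u+w\log t).
\end{equation*}
Hence $F(R(\theta(t),\xi(u)))$ is the product of $F(\xi(u+w\log t))$ and a unit. Since $F(\xi(u))\in(u)^{2S}$, it lies in the ideal $(t-1,u)^{2S}$. Applying $(\partial/\partial u)^\tau$ and setting $u=0$ proves the claim.

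The coefficients of $F_\tau$ are integral, so $|f_\tau|_r\leq|\theta|_r^{\delta D}$ for all $r>0$. If $f_\tau\neq0$, we apply Lemma \ref{lemma:schwarz} and Proposition \ref{prop:growth} with $\log r=(\log S)^2$. For large $T$, we obtain
\begin{equation*}
2\log|f_\tau|_1\leq O\bigl(D(\log S)^{2\rho}\bigr)-S(\log S)^2\leq-\tfrac12S(\log S)^2 .
\end{equation*}
Now let $\sigma=\chi(\zeta)$, with $\zeta\in\mu_\ell$. We have $\tilde\sigma=\lambda\,\theta(\zeta)$ for some $\lambda\in\C_p^\times$ which does not depend on $T$. Since $|\zeta|=1$, it follows that
\begin{equation*}
|F_\tau(\tilde\sigma)|=|\lambda|^{\delta D}|f_\tau(\zeta)|\leq\exp\bigl(O(D)-\tfrac14S(\log S)^2\bigr),
\end{equation*}
and this also holds if $f_\tau=0$. Comparing with \eqref{eq:liouville}, we see that $F_\tau(\tilde\sigma)=0$ once $T$ is large. By \eqref{eq:order}, the form $F$ vanishes to order at least $nT+1$ along $W$ at every point of $\Sigma$.

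\medskip
\emph{The zero estimate.} Let $G'\neq G_\C$ be the subgroup provided by Theorem \ref{thm:philippon}. Suppose first that $G'\neq0$, and put $k=n-\dim G'\geq1$. By \eqref{eq:nosubgroup}, the space $W_\C\cap\Lie G'$ has codimension $k$ in $W_\C$. Thus $T^k\leq c_0D^k$, which contradicts \eqref{eq:DT} for large $T$. Therefore $G'=0$, and
\begin{equation*}
\ell\,T^{n-1}\leq c_0D^n\leq c_0c_1T^{n-1}.
\end{equation*}
This contradicts the choice of $\ell$.
\end{proof}

\begin{rmk}
\label{rmk:relations}
Theorem \ref{thm:main} and Proposition \ref{prop:residue}\thinspace\ref{res:general} answer Question \ref{quest:2} for differentials with arbitrary poles. Consider a $\Qb$-linear relation between toric periods of groups $G_1,\dots,G_m$. By bilinearity and \eqref{eq:functoriality}, it can be written as $\langle\omega,\chi\rangle=0$ on $G=\prod G_i$. The theorem, applied to $W=\ker\omega$, gives a subgroup $\iota\colon H\hookrightarrow G$ with $\chi=\iota\circ\chi'$ and $\iota^*\omega=0$. The relation is then the instance $\langle\omega,\iota\circ\chi'\rangle=\langle\iota^*\omega,\chi'\rangle$ of \eqref{eq:functoriality}. Inhomogeneous relations are included, since $1$ is a toric period of $\Gm$.
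\end{rmk}

\section{Linear relations}
\label{sec:relations}
\subsection{Algebraic toric periods}
We first determine when a single toric period is algebraic.

\begin{prop}
\label{prop:algebraic}
Let $\chi$ be a cocharacter which generates $G$, and let $\omega$ be an invariant differential on $G$. Then $\langle\omega,\chi\rangle\in\Qb$ if and only if $\omega$ is an algebraic multiple of $d\psi/\psi$ for some homomorphism $\psi\colon G\to\Gm$.
\end{prop}
\begin{proof}
The units of $\OO(\Gm^{\an})$ are monomials, so $\psi(\chi(t))=t^k$ for some $k\in\Z$. Then $\langle d\psi/\psi,\chi\rangle=k$, which proves one implication.

Conversely, suppose that $\langle\omega,\chi\rangle=a\in\Qb$. Let $H\subset\Gm\times G$ be generated by $t\mapsto(t,\chi(t))$. By Theorem \ref{thm:main}, the differential $\omega-a\,dt/t$ vanishes on $H$. If $H=\Gm\times G$, then $\omega=0$.

Otherwise, since $H$ surjects onto $G$, the group $(\Gm\times G)/H$ is a non-zero quotient of $\Gm$, hence isomorphic to $\Gm$. So $H$ is the kernel of a character $(t,x)\mapsto t^k\psi(x)$. It follows that $\omega-a\,dt/t$ is an algebraic multiple of $k\,dt/t+d\psi/\psi$, and we conclude by restricting to $G$.
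\end{proof}

\begin{cor}
\label{cor:generating}
Let $\chi$ be a cocharacter which generates an abelian variety $B$. Then $\langle\eta,\chi\rangle$ is transcendental for every non-zero $\eta\in\HdR(B)$.
\end{cor}
\begin{proof}
Let $V$ be the kernel of $B^\natural\to B$, and let $H\subset B^\natural$ be generated by $\chi^\natural$. Since $H$ surjects onto $B$, the quotient $B^\natural/H$ is a quotient of $V$. The universal property of $B^\natural$ gives $\Hom(B^\natural,\Ga)=0$, so $H=B^\natural$. A homomorphism $B^\natural\to\Gm$ is trivial on $V$, hence factors through $B$, hence is trivial. The corollary now follows from Proposition \ref{prop:algebraic}.
\end{proof}

\begin{cor}
\label{cor:independence}
Let $A_1,\dots,A_m$ be simple and pairwise non-isogenous abelian varieties. For each $i$, let $(\chi_{ij})_{1\leq j\leq s_i}$ be cocharacters of $A_i$ which are linearly independent over $\End(A_i)$, and let $(\eta_{ik})_k$ be a basis of $\HdR(A_i)$. Then $1$ and the numbers $\langle\eta_{ik},\chi_{ij}\rangle$ are linearly independent over $\Qb$.
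\end{cor}
\begin{proof}
Consider the cocharacter $\chi=(\chi_{ij})$ of $B=\prod A_i^{s_i}$. If it factored through a proper abelian subvariety, it would be killed by a non-zero homomorphism $B\to A_i$ for some $i$. This would be a non-trivial relation between $\chi_{i1},\dots,\chi_{is_i}$ over $\End(A_i)$. So $\chi$ generates $B$. A non-trivial linear combination of the $\langle\eta_{ik},\chi_{ij}\rangle$ has the form $\langle\eta,\chi\rangle$ with $\eta\in\HdR(B)$ non-zero, and is transcendental by Corollary \ref{cor:generating}.
\end{proof}

Note that a single non-trivial cocharacter of a simple abelian variety is always independent over the endomorphism ring, because non-zero endomorphisms have finite kernel.

\subsection{Proof of Theorems \ref{thm:curves}, \ref{thm:abelian} and \ref{thm:monodromy}}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Let $\eta$ be the restriction of $[\omega]$ to $A_e$. By Proposition \ref{prop:residue}\thinspace\ref{res:second} and \eqref{eq:functoriality}, we have $\Res_e\omega=\pm\langle\eta,\chi_e\rangle$. This is zero if $\eta=0$, and is transcendental otherwise, by Corollary \ref{cor:generating}. If $J$ is simple and $e$ is non-separating, then $A_e=J$ by Proposition \ref{prop:residue}\thinspace\ref{res:nonsep}.
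\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
The statement is invariant under isogeny, so we may assume that $A=\prod A_i^{n_i}$. Put $D_i=\End(A_i)\otimes\Q$. Then $\End(A)\otimes\Q=\prod M_{n_i}(D_i)$, and
\begin{equation*}
\HdR(A)\otimes_{\End(A)}Y(A)=\bigoplus_i\HdR(A_i)\otimes_{D_i}\bigl(Y(A_i)\otimes\Q\bigr),
\end{equation*}
compatibly with the pairings. The space $Y(A_i)\otimes\Q$ has dimension $s_i=t_i/[D_i:\Q]$ over the division algebra $D_i$. Choose a basis $\chi_{i1},\dots,\chi_{is_i}$ of it in $Y(A_i)$, and a basis $(\eta_{ik})_k$ of $\HdR(A_i)$. The $\eta_{ik}\otimes\chi_{ij}$ form a $\Qb$-basis of the right-hand side, with $\sum2g_is_i$ elements. We conclude by Corollary \ref{cor:independence}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monodromy}]
Suppose that $\eta$ is pulled back from a quotient $B$ with potentially good reduction. Then $Y(B)=0$, so $N\eta=0$ by \eqref{eq:functoriality} and \eqref{eq:kerN}.

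For the converse, we may replace $A$ by an isogenous product $\prod B_j$ of simple abelian varieties. Write $\eta=\sum\eta_j$, with $\eta_j\in\HdR(B_j)$. If $B_j$ does not have potentially good reduction, there is a non-zero $\chi\in Y(B_j)$, and it generates $B_j$. By \eqref{eq:kerN} we have $\langle\eta_j,\chi\rangle=0$, so $\eta_j=0$ by Corollary \ref{cor:generating}. Hence $\eta$ is pulled back from the product of the remaining factors.
\end{proof}

\section{Examples}
\label{sec:examples}

\begin{example}[Corollary \ref{cor:independence}]
Let $q_1,\dots,q_m\in\C_p$ satisfy $0<|q_i|<1$ and $j(q_i)\in\Qb$. Assume that $q_i^a\neq q_k^b$ for all $i\neq k$ and $a,b\geq1$. We show that the $2m+1$ numbers
\begin{equation*}
1,\qquad E_4(q_i)^{1/4},\qquad \frac{E_2(q_i)}{E_4(q_i)^{1/4}}\qquad(1\leq i\leq m)
\end{equation*}
are linearly independent over $\Qb$.

For $q=q_i$, put $C=E_4(q)^{1/4}$ and
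\begin{equation*}
\wp(z)=\frac1{12}+\sum_{k\in\Z}\frac{q^kz}{(1-q^kz)^2}-2\sum_{k\geq1}\frac{kq^k}{1-q^k}.
\end{equation*}
The functions $x=C^{-2}\wp(z)$ and $y=C^{-3}z\wp'(z)$ identify $\Gm^{\an}/q^{\Z}$ with the elliptic curve
\begin{equation*}
y^2=4x^3-\frac{x}{12}+\frac{E_6(q)}{216\,C^6}.
\end{equation*}
This curve is defined over $\Qb$, because $E_6^2/E_4^3=1-1728/j$. On the annulus $e=\{|q|<|z|<1\}$, the constant term of $\wp$ is $E_2(q)/12$. Therefore
\begin{equation*}
\Res_e\frac{dx}{y}=C\quad\text{and}\quad\Res_e\frac{x\,dx}{y}=\frac{E_2(q)}{12\,C}.
\end{equation*}
As $C\neq0$, the cocharacter $\chi_e$ is non-trivial. By Tate's isogeny criterion, our assumption on the $q_i$ means that the $m$ curves are pairwise non-isogenous. The claim follows from Proposition \ref{prop:residue}\thinspace\ref{res:second} and Corollary \ref{cor:independence}.
\end{example}

\begin{example}[Theorem \ref{thm:curves}]
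Consider the genus $2$ curve
\begin{equation*}
X\colon y^2=x^5-x-1
\end{equation*}
and the prime $p=19$. The quintic has Galois group $S_5$, so $\End(J)=\Z$ by a theorem of Zarhin \cite{Zarhin}. Its discriminant is $2869=19\cdot151$. Hence the reduction of $X$ is irreducible with a single node, and the points reducing to the node form a non-separating annulus $e$. The differentials $x^k\,dx/y$, for $0\leq k\leq3$, give a basis of $\HdR(X)$. Their four residues on $e$, together with $1$, are therefore linearly independent over $\Qb$. Here $J$ has toric rank $1$, so it is not uniformised by a torus.
\end{example}

\begin{example}[Theorem \ref{thm:curves}]
Let $\alpha_1,\dots,\alpha_m,\beta$ be $p$-integral rational numbers in the interval $(0,1)$. Let $x_1,\dots,x_m\in\Qb$ be distinct, with $0<|x_i|<1$. Then the $p$-adic value of the Lauricella series
\begin{equation*}
F_D(\beta;\alpha;1;x)=\sum_{k\in\Z_{\geq0}^m}\frac{(\beta)_{|k|}}{|k|!}\prod_{i=1}^m\frac{(\alpha_i)_{k_i}}{k_i!}\,x_i^{k_i}
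\end{equation*}
is transcendental; here $|k|=\sum k_i$ and $(a)_k=a(a+1)\cdots(a+k-1)$.

Indeed, this value is the constant term of the algebraic function
\begin{equation*}
y=(1-z^{-1})^{-\beta}\prod_{i=1}^m(1-x_iz)^{-\alpha_i},
\end{equation*}
expanded on $\{1<|z|<\min_i|x_i|^{-1}\}$. The expansion embeds this annulus in the curve $X$ with function field $\Qb(z,y)$, and the constant term is the residue of $\omega=y\,dz/z$. At the points $z=0$, $1$, $x_i^{-1}$ and $\infty$, the local exponents of $\omega$ are $\beta-1$, $-\beta$, $-\alpha_i$ and $\sum\alpha_i-1$. All of them exceed $-1$, so $\omega$ is regular on $X$. Finally, the series has coefficients in $\Z_p$, so its value is congruent to $1$ and in particular non-zero.
\end{example}

\begin{example}[Corollary \ref{cor:independence}]
Let $f$ be a normalised newform of weight $2$ and trivial character, whose level is square-free and divisible by $p$. Let $F$ be its coefficient field and $A_f$ the associated abelian variety over $\Q$. The conjugates $f'$ of $f$ define a basis $(\omega_{f'})$ of the regular differentials on $A_f$ over $\Qb$.

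The variety $A_f$ is semistable and has purely toric reduction at $p$ \cite{DR}. By a theorem of Ribet \cite{Ribet75}, all homomorphisms between semistable abelian varieties over $\Q$ are defined over $\Q$. Together with the description of the rational homomorphisms in \cite{Ribet80}, this shows that $\End(A_f)\otimes\Q=F$ over $\Qb$, and that non-conjugate newforms give non-isogenous varieties.

In particular, $Y(A_f)\otimes\Q$ is a line over $F$. As $\omega_f$ is an eigenvector for $F$, all its toric periods are algebraic multiples of a single one, $\Omega_f=\langle\omega_f,\chi\rangle$, where $\chi\in Y(A_f)$ is non-zero. We conclude that $1$ and the numbers $\Omega_f$, as $f$ runs through all these newforms of all these levels, are linearly independent over $\Qb$.
\end{example}

\end{document}
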